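\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Geo}{\mathsf{Geo}}
\newcommand{\ER}{\mathsf{G}}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\dkl}{\mathrm{D}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\scap}{\mathrm{cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\bG}{\bm{G}}
\newcommand{\bN}{\bm{N}}
\newcommand{\bH}{\bm{H}}
\newcommand{\bR}{\bm{R}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bv}{\bm{v}}
\newcommand{\by}{\bm{y}}
\newcommand{\bg}{\bm{g}}
\newcommand{\bh}{\bm{h}}
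\newcommand{\br}{\bm{r}}
\newcommand{\bff}{\bm{f}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\Tail}{\overline{\Phi}}

\begin{document}

\title{A short proof of the testing threshold\\ for sparse random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the random geometric graph $\Geo_d(n,p)$, each of $n$ vertices receives an independent uniform vector in $\Sph$. Two vertices are adjacent when their inner product passes a threshold calibrated to give edge probability $p$. Liu, Mohanty, Schramm, and Yang proved that for $p=\frac{\alpha}{n}$ with $\alpha$ constant, this graph is indistinguishable from the Erd\H{o}s--R\'enyi graph $\ER(n,p)$ once $d=\Omega(\log^{36}n)$.

We give a short, elementary proof of their theorem, which needs only $d\gg\log^6 n$. Refining one estimate lowers the requirement to $d\gg\log^3 n$. This is optimal, and proves a conjecture of Bubeck, Ding, Eldan, and R\'acz.

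The proof measures how much the graph, together with $k$ revealed vectors, says about one further vector. These quantities satisfy a contracting inequality, which we solve by taking a maximum over $k$. We use no belief propagation, optimal transport, or local tree structure.
\end{abstract}

\section{Introduction}

Random geometric graphs model networks whose edges reflect hidden features of the vertices. To sample $\bG\sim\Geo_d(n,p)$, draw $\bv_1,\ldots,\bv_n$ independently and uniformly from the unit sphere $\Sph$, and join $i$ to $j$ when $\langle\bv_i,\bv_j\rangle\ge\tau$. The threshold $\tau$ is set so that each edge appears with probability $p$. The edges are dependent, but the dependence fades as $d$ grows. How large must $d$ be before no test can tell $\Geo_d(n,p)$ from the Erd\H{o}s--R\'enyi graph $\ER(n,p)$?

We consider constant average degree, $p=\frac{\alpha}{n}$. Bubeck, Ding, Eldan, and R\'acz \cite{BDER16} showed that counting triangles separates the two models when $d\ll\log^3 n$, and conjectured that no test does when $d\gg\log^3 n$. Liu, Mohanty, Schramm, and Yang \cite{LMSY22} came within logarithmic factors of this. Their main theorem states that for fixed $\alpha\ge1$, the total variation distance tends to $0$ if $d=\Omega(\log^{36}n)$.

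Their proof describes the law of the vectors conditioned on the graph by running belief propagation on trees of depth up to $\frac{\log n}{\log\log n}$. To make this rigorous they develop transport estimates for caps, a martingale analysis of intersections of caps and their complements, and a coupling with Erd\H{o}s--R\'enyi graphs. We show that all of this can be replaced by removing a single vertex, provided that we allow some of the other vectors to be revealed.

\subsection{Our results}

Our first result contains the main theorem of \cite{LMSY22}. We write $\dkl$ for relative entropy.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there is a constant $C$ such that, for all sufficiently large $n$ and all $d\ge C\log^6 n$,
\[
\dkl\left(\Geo_d\left(n,\tfrac{\alpha}{n}\right)\,\middle\|\,\ER\left(n,\tfrac{\alpha}{n}\right)\right)\le C\left(\frac{\log^3 n}{\sqrt d}+\frac1n\right).
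\]
By Pinsker's inequality, $\dtv\left(\Geo_d(n,\frac{\alpha}{n}),\ER(n,\frac{\alpha}{n})\right)\to0$ whenever $d\gg\log^6 n$, and in particular whenever $d=\Omega(\log^{36}n)$.
\end{theorem}

The proof uses only basic properties of mutual information and three textbook tail estimates. One step is deliberately crude. Improving that step, and changing nothing else, gives the conjectured exponent.

\begin{theorem}\label{thm:sharp}
For every $\alpha>0$ there is a constant $C$ such that, for all sufficiently large $n$ and all $d\ge C\log^3 n$,
\[
\dkl\left(\Geo_d\left(n,\tfrac{\alpha}{n}\right)\,\middle\|\,\ER\left(n,\tfrac{\alpha}{n}\right)\right)\le C\left(\sqrt{\frac{\log^3 n}{d}}+\frac1n\right).
\]
In particular, the total variation distance tends to $0$ whenever $d\gg\log^3 n$.
\end{theorem}

Together with the triangle test, this places the testing threshold at $d\asymp\log^3 n$. Our constants grow rapidly with $\alpha$, and we make no claim about growing average degree, which is covered by a second theorem of \cite{LMSY22} and by the work below.

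\subsection{Prior and related work}

\paragraph{Prior works.}
Devroye, Gy\"orgy, Lugosi, and Udina \cite{DGLU11} began the study of $\Geo_d(n,p)$ in high dimension. For constant $p$, the threshold $d\asymp n^3$ was found in \cite{BDER16}. For $p=\frac{\alpha}{n}$, Brennan, Bresler, and Nagaraj \cite{BBN20} proved indistinguishability for $d\gg n^{3/2}\operatorname{polylog}n$, and \cite{LMSY22} reduced this to polylogarithmic dimension.

For general $p\le\frac12$ the threshold is expected at $d\asymp(np\log\frac1p)^3$. Hunter, Milojevi\'c, and Sudakov \cite{HMS26} confirmed this for $n^{-1/5}\operatorname{polylog}n\le p\le\frac13$. Du, Mao, Sun, Wu, and Xu confirmed it for $p\gtrsim n^{-2/3}/\log n$ \cite{DMSWX26a}, and then for $p\to0$ with $p\ge n^{-1+\delta}$, for any fixed $\delta>0$ \cite{DMSWX26b}. None of these results reaches polylogarithmic dimension. For constant average degree, \cite{DMSWX26b} still records $\log^{36}n$ as the best bound, and we know of no earlier proof of that bound other than the one in \cite{LMSY22}.

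\paragraph{Techniques.}
Three ideas come from \cite{LMSY22}. The first is to apply the chain rule one vertex at a time, a variant of the edge-by-edge argument of \cite{BBN20}. The second is to study the probability that a neighborhood \emph{contains} a given set. The third is that averaging over caps flattens bounded densities. We prove what we need of each from scratch.

The closest argument to ours in structure is that of \cite{DMSWX26b}, which builds on the posterior analysis of Mao, Wu, and Xu \cite{MWX26}. It also removes a vertex, discards a few of its edges, and arrives at a self-bounding inequality. Its unknowns are posterior moments of spherical harmonics of bounded degree, and its truncations rely on $np\ge n^{\delta}$. Our unknowns are $L^1$ distances between posterior and prior, so no harmonic expansion is needed.

Revealing (or \emph{pinning}) some hidden variables is a familiar device in the cavity method and in rounding algorithms \cite{Mon08,RT12,CKPZ18}, although we use no pinning lemma. In the appendix we compare two independent samples from a posterior. This too is standard, and it is applied to geometric graphs in \cite{DMSWX26a}.

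\subsection*{Organization of the paper}
Section~\ref{sec:overview} sketches the argument and Section~\ref{sec:prelims} lists the facts we use. Section~\ref{sec:caps} estimates the measure of an intersection of caps. Section~\ref{sec:nbhd} applies this estimate to the neighborhood of one vertex, and Section~\ref{sec:tv} completes the proof of Theorem~\ref{thm:main}. Appendix~\ref{app:sharp} is needed only for Theorem~\ref{thm:sharp}.

\section{Technical overview}\label{sec:overview}

\subsection{Pinned vectors}
By the chain rule, it suffices to show that the neighborhood of vertex $n$ shares $o(\frac1n)$ information with the rest of the graph. We bound a more general quantity. Reveal the graph on $[n-1]$, the vectors $\bv_1,\ldots,\bv_k$, and $\bv_n$. Let $I_k$ be the information this gives about the neighbors of $n$ outside $[k]$. Our target is $I_0=o(\frac1n)$.

Alongside $I_k$ we track $\theta_k$, the mean squared $L^1$ distance from uniform of the posterior of $\bv_n$, given the whole graph and $\bv_1,\ldots,\bv_k$. Vertex $n$ has a pinned neighbor with probability at most $kp$, and its other edges are accounted for by $I_k$. Hence
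\begin{equation}\label{eq:ov1}
\theta_k\lesssim I_k+kp .
\end{equation}

\subsection{Neighborhood containment}
Inclusion--exclusion writes the law of a neighborhood in terms of the probabilities that it contains each set $T$. The coefficients have bounded total weight because $np$ is constant. So Jensen's inequality disposes of the non-edges, and leaves a sum in which the sets of size $t$ have total weight at most $(2\alpha)^t/t!$.

The second moment of a containment probability is a quadratic form in the posterior density of $(\bv_i)_{i\in T}$. Its kernel is the normalized measure of an intersection of $2t$ caps, which is close to $1$ when the centers are nearly orthogonal. The constant $1$ cancels, and we gain a small factor $\eps$.

\subsection{Closing the recursion}
To control the joint posterior of $t$ vectors, we pin them one after another. This brings in $\theta_k,\ldots,\theta_{k+t-1}$. With $\theta=\max_k\frac{\theta_k}{k+1}$, the outcome is
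\begin{equation}\label{eq:ov2}
I_k\lesssim\eps(k+1)\theta+n^{-2}.
\end{equation}
Together, \eqref{eq:ov1} and \eqref{eq:ov2} give $\theta\lesssim\eps\theta+p$. Thus $\theta\lesssim p$, and $I_0\lesssim\eps p+n^{-2}$, as required.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Basic notation.}
Fix $\alpha>0$, and put $p=\frac{\alpha}{n}$ and $\ell=\log n$. Throughout, $d\ge\ell^3$ and $n$ is sufficiently large in terms of $\alpha$. In particular $e^{-2\ell}\le p\le\frac13$ and $\tau\ge0$. The constants $C$, and those in $O(\cdot)$, depend only on $\alpha$ and may change between occurrences.

Random objects are set in boldface. We write $\bG_m$ for the subgraph of $\bG$ induced on $[m]$, and $N_{\bG}(i)$ for the neighborhood of $i$. The uniform probability measure on $\Sph$, or on a power of $\Sph$, is $\rho$. Densities, integrals, and norms $\|\cdot\|_q$ of functions on these spaces refer to $\rho$, while $|\cdot|$ is the Euclidean norm of a vector. The set $\scap(x)=\{y\in\Sph:\langle x,y\rangle\ge\tau\}$ has measure $p$.

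\subsection{Divergences between probability distributions}
The mutual information $I(\bm{X};\bm{Y})$ is the expected relative entropy of the conditional law of $\bm X$ given $\bm Y$ with respect to the law of $\bm X$. We use the chain rule and the data processing inequality, as well as Pinsker's inequality $2\,\dtv(\nu,\mu)^2\le\dkl(\nu\|\mu)$; see \cite{CT06}. For a density $f$, the last of these reads $\|f-1\|_1^2\le2\,\dkl(f\rho\|\rho)$.

\subsection{Sphere caps and Gaussian tails}
\begin{fact}\label{fact:tails}
Let $z\ge0$, let $\bg\sim\mathcal N(0,\mathrm{Id}_d)$, and let $\Tail(z)=\Pr[\mathcal N(0,1)\ge z]$.
\begin{enumerate}
\item[(a)] For every unit vector $x$, $\rho\{y:\langle x,y\rangle\ge z\}\le e^{-dz^2/2}$ \textup{\cite[Lemma 2.2]{Bal97}}.
\item[(b)] The vector $\bg/|\bg|$ has law $\rho$ and is independent of $\bR=|\bg|/\sqrt d$. For an absolute constant $c>0$, $\Pr[|\bR-1|>z]\le2e^{-cdz^2}$ \textup{\cite[Theorem 3.1.1]{Ver18}}.
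\item[(c)] $0\le-(\log\Tail)'(z)\le z+1$ \textup{\cite{Bir42}}.
\end{enumerate}
\end{fact}

\section{Concentration for intersections of caps}\label{sec:caps}

In this section we show that caps with nearly orthogonal centers behave like independent events. For $y=(y_1,\ldots,y_s)\in(\Sph)^s$, let $\Delta(y)$ be the operator norm of $(\langle y_i,y_j\rangle)_{i,j}-\mathrm{Id}_s$, and define
\[
Z(y)=p^{-s}\rho\Big(\bigcap_{i=1}^s\scap(y_i)\Big),\qquad
u(y)=\ell\,\Delta(y)+\gamma,\qquad
\gamma=\sqrt{\frac{\ell^3}{d}}+\frac1n .
\]

\begin{lemma}\label{lem:caps}
For $1\le s\le2\ell$ and every $y\in(\Sph)^s$,
\[
|Z(y)-1|\le Cs^2\,u(y)\,e^{Cs\,u(y)} .
\]
\end{lemma}

\begin{proof}
Write $\Delta,u,Z$ for the values at $y$. If $\Delta>\frac12$, then $u\ge1$ and $0\le Z\le p^{-s}\le e^{4su}$, which suffices. So assume $\Delta\le\frac12$.

We first solve the Gaussian version of the problem. Let $a=\tau\sqrt d$, so that $a\le2\sqrt\ell$ by Fact~\ref{fact:tails}(a), and let
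\[
\Gamma(b)=\Pr\big[\langle\bg,y_i\rangle\ge ba\text{ for all }i\big].
\]
The covariance matrix of $(\langle\bg,y_i\rangle)_{i\le s}$ has its eigenvalues in $[1-\Delta,1+\Delta]$. The density of this vector is therefore at most $(\frac{1+\Delta}{1-\Delta})^{s/2}$ times that of $\mathcal N(0,(1+\Delta)\mathrm{Id}_s)$, and at least $(\frac{1-\Delta}{1+\Delta})^{s/2}$ times that of $\mathcal N(0,(1-\Delta)\mathrm{Id}_s)$. Integrating and using Fact~\ref{fact:tails}(c), we get for $|b-1|\le\frac12$ that
\begin{equation}\label{eq:gauss}
\Gamma(b)=\Tail(a)^s\exp\big(O(s\ell(\Delta+|b-1|))\big).
\end{equation}
In particular $\Gamma(b)\ge e^{-Cs\ell}$ in this range.

Now let $V=p^sZ$, which is the probability that $\langle\bg,y_i\rangle\ge a\bR$ for all $i$. This event is independent of $\bR$, so for $0<\eta\le\frac12$,
\[
\Gamma(1+\eta)-\Pr[\bR>1+\eta]\ \le\ V\ \le\ \frac{\Gamma(1-\eta)}{\Pr[\bR\ge1-\eta]} .
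\]
On the right take $\eta=C\sqrt{\ell/d}$, making the denominator at least $1-\frac1n$. On the left take $\eta=C\sqrt{s\ell/d}$, making the subtracted term at most $\frac1n\Gamma(1+\eta)$. Both choices are possible by Fact~\ref{fact:tails}(b), and both are $o(1)$. Then \eqref{eq:gauss} gives
\[
-Cs^2u\le\log\big(V/\Tail(a)^s\big)\le Csu .
\]
For a single cap we have $V=p$ and $\Delta=0$, so this says that $|\log(p/\Tail(a))|\le C\gamma$. Hence $-Cs^2u\le\log Z\le Csu$ in general. The lemma follows from $1-e^{-z}\le z$ and $e^z-1\le ze^z$.
\end{proof}

\section{Distribution of a neighborhood}\label{sec:nbhd}

In this section we bound the information available about the neighborhood of vertex $n$ in terms of the posteriors of the other vectors.

\subsection{Setup and outline}
For $0\le k\le n-1$, let $\calF_k=(\bG_{n-1},\bv_1,\ldots,\bv_k)$. Fix a nonempty set $T\subseteq\{k+1,\ldots,n-1\}$, and write $t=|T|$ and $\bv_T=(\bv_i)_{i\in T}$. Let $\bff=\bff_{k,T}$ be the conditional density of $\bv_T$ given $\calF_k$. For $x\in\Sph$ and $y\in(\Sph)^t$, define
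\[
K(x,y)=p^{-t}\prod_{i=1}^t\Ind[y_i\in\scap(x)],\qquad
\br(x)=\br_{k,T}(x)=\int K(x,y)\bff(y)\,d\rho(y).
\]
Since $\bv_n$ is independent of the other vectors,
\begin{equation}\label{eq:contain}
\Pr[T\subseteq N_{\bG}(n)\mid\calF_k,\bv_n]=p^t\,\br(\bv_n).
\end{equation}
Directly from the definitions,
\begin{equation}\label{eq:kernel}
\int K(x,y)\,d\rho(y)=1,\quad \int K(x,y)\,d\rho(x)=Z(y),\quad \int K(x,y)K(x,y')\,d\rho(x)=Z(y,y'),
\end{equation}
where $(y,y')$ is regarded as a $2t$-tuple. In particular $\E\br(\bv_n)=\E Z(\bv_T)=1$.

We measure deviations with the function
\[
\psi(z)=|z|\log(1+|z|).
\]
It is even and convex, and it satisfies $\psi(z)\le z^2$ and $\psi(\lambda z)\le\lambda^2\psi(z)$ for $\lambda\ge1$. The main estimate of this section is the following contraction.

\begin{lemma}\label{lem:contract}
Suppose $d\ge\ell^6$, and let $\eps=\frac{\ell^3}{\sqrt d}+\frac1n$. For all $k$ and $T$ as above,
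\begin{equation}\label{eq:contract}
\E\psi(\br(\bv_n)-1)\le C^t\left(\eps\,\E\|\bff-1\|_1^2+n^{-2}\right).
\end{equation}
\end{lemma}

We prove it in Section~\ref{sec:contract}, after a rough bound on $\bff$. In Section~\ref{sec:ie} we show that containment probabilities control relative entropy.

\subsection{Posterior densities are bounded}
The edges at $T$ can usually be written down with $O(\ell^2)$ bits, so they cannot say much about $\bv_T$.

\begin{lemma}\label{lem:bounded}
There is $M=O(\ell^2)$ such that, if $t\le\ell$, the event $\calE=\{\|\bff\|_\infty\le e^M\}$ satisfies
\[
\E\big[(1+\br(\bv_n))\Ind_{\overline{\calE}}\big]\le3n^{-3}.
\]
\end{lemma}

\begin{proof}
Split $\calF_k$ into the set $\bH$ of edges of $\bG_{n-1}$ that meet $T$, and the rest, $\bW=(\bG_{n-1}-T,\bv_1,\ldots,\bv_k)$. Let $\pi(H)=\Pr[\bH=H\mid\bW]$. Since $\bW$ is independent of $\bv_T$, Bayes' rule gives $\bff\le1/\pi(\bH)$.

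Call an edge set \emph{small} if it touches at most $L=\lceil(8\alpha+3)\ell\rceil$ vertices outside $T$. At most $n^L2^{t(t+L)}=e^{O(\ell^2)}$ values of $\bH$ are small. On $\overline{\calE}$ we have $\pi(\bH)<e^{-M}$. Summing over the small values, for a suitable $M=O(\ell^2)$,
\[
\Pr[\bH\text{ is small and }\overline{\calE}]\le e^{O(\ell^2)-M}\le\tfrac12p^tn^{-3}.
\]
Given $\bv_T$, the remaining vertices have a neighbor in $T$ independently, each with probability at most $tp$. So
\[
\Pr[\bH\text{ is not small}\mid\bv_T]\le\tbinom nL(tp)^L\le(e\alpha t/L)^L\le e^{-L}\le n^{-3}.
\]
The event $\calE$ is determined by $\calF_k$, and $\E[\br(\bv_n)\mid\calF_k]=\E[Z(\bv_T)\mid\calF_k]$ by \eqref{eq:kernel}. The quantity to be bounded thus equals $\E[(1+Z(\bv_T))\Ind_{\overline{\calE}}]$. Small $\bH$ contribute at most $n^{-3}$, because $1+Z\le2p^{-t}$. The others contribute at most $2n^{-3}$, because $\E Z(\bv_T)=1$.
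\end{proof}

\subsection{Neighborhood containment probabilities}\label{sec:contract}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Since $0\le\br\le p^{-t}$, we always have $\psi(\br-1)\le3t\ell(1+\br)$. If $t>\ell$, the left side of \eqref{eq:contract} is therefore at most $6t^2\le C^te^{-2t}\le C^tn^{-2}$. So assume $t\le\ell$. By Lemma~\ref{lem:bounded}, the event $\overline{\calE}$ contributes at most $9\ell^2n^{-3}\le n^{-2}$. On $\calE$ we use $\psi(z)\le z^2$, so it remains to bound $\E[\|\br-1\|_2^2\,\Ind_{\calE}]$.

By \eqref{eq:kernel}, $\br(x)-1=\int K(x,y)(\bff(y)-1)\,d\rho(y)$. Square this and integrate over $x$. Since $\bff-1$ has integral zero, we may subtract $1$ from the resulting kernel $Z(y,y')$:
\[
\|\br-1\|_2^2=\iint(\bff(y)-1)(\bff(y')-1)\big(Z(y,y')-1\big)\,d\rho(y)\,d\rho(y').
\]
Consequently, for any set $B$ of $2t$-tuples,
\begin{equation}\label{eq:split}
\|\br-1\|_2^2\le\|\bff-1\|_1^2\cdot\sup_{\overline B}|Z-1|+\iint_B(\bff(y)+1)(\bff(y')+1)\,|Z(y,y')-1|\,d\rho(y)\,d\rho(y').
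\end{equation}

Let $B$ consist of the tuples in which some two entries have inner product larger than $\delta=A\ell/\sqrt d$ in absolute value, for a constant $A$. By Fact~\ref{fact:tails}(a), $\rho(B)\le4t^2e^{-A^2\ell^2/2}$. On $\calE$ the integrand in \eqref{eq:split} is at most $4e^{2M}p^{-2t}=e^{O(\ell^2)}$. So for $A$ large enough, the integral is at most $n^{-2}$.

Outside $B$, bounding the operator norm by the largest absolute row sum gives $\Delta\le2t\delta$. Hence $u\le2\ell^2\delta+\gamma\le C\eps$. As $\eps\le2$, Lemma~\ref{lem:caps} gives $\sup_{\overline B}|Z-1|\le C^t\eps$. Taking expectations in \eqref{eq:split} over the event $\calE$ finishes the proof.
\end{proof}

\subsection{From containment probabilities to relative entropy}\label{sec:ie}
The next lemma involves no geometry. It is all we need in order to handle non-edges.

\begin{lemma}\label{lem:ie}
Let $U$ be a set of size at most $n$, and let $\mu$ be the law of a subset that includes each element of $U$ independently with probability $p$. Let $\bN\subseteq U$ have an arbitrary law $\nu$, and put $r_T=p^{-|T|}\Pr[T\subseteq\bN]$. Then
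\[
\dkl(\nu\|\mu)\le2e^{3\alpha}\sum_{\emptyset\ne T\subseteq U}(2p)^{|T|}\,\psi(r_T-1).
\]
\end{lemma}

\begin{proof}
Let $z_S=\nu(S)/\mu(S)-1$. The expression $(1+z)\log(1+z)-z$ is at most $\psi(z)$ for $z\ge0$, and at most $z^2\le2\psi(z)$ for $-1\le z\le0$. Therefore
\[
\dkl(\nu\|\mu)=\sum_S\mu(S)\big((1+z_S)\log(1+z_S)-z_S\big)\le2\sum_S\mu(S)\psi(z_S).
\]
By inclusion--exclusion, $\nu(S)=\sum_{T\supseteq S}(-1)^{|T\setminus S|}p^{|T|}r_T$. The same formula with every $r_T$ replaced by $1$ gives $\mu(S)$. Subtracting,
\[
|z_S|\le\sum_{T\supseteq S}\frac{p^{|T|}}{\mu(S)}\,|r_T-1| .
\]
The weights in this sum add up to $\lambda_S=(\frac{1+p}{1-p})^{|U\setminus S|}\in[1,e^{3\alpha}]$. By the scaling property of $\psi$ and Jensen's inequality,
\[
\psi(z_S)\le\lambda_S^2\,\psi(z_S/\lambda_S)\le\lambda_S\sum_{T\supseteq S}\frac{p^{|T|}}{\mu(S)}\,\psi(r_T-1).
\]
Multiply by $\mu(S)$ and sum over $S$. Each $T$ occurs $2^{|T|}$ times, and $r_\emptyset=1$.
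\end{proof}

\section{Total variation bound}\label{sec:tv}

In this section we prove Theorem~\ref{thm:main}. For $0\le k\le n-1$, let $\bN_k=N_{\bG}(n)\setminus[k]$, and let $\bphi_k$ be the conditional density of $\bv_n$ given $(\bG,\bv_1,\ldots,\bv_k)$. Define
\[
I_k=I\big(\bN_k\,;\,(\calF_k,\bv_n)\big),\qquad
\theta_k=\E\|\bphi_k-1\|_1^2,\qquad
\theta=\max_{0\le k\le n-1}\frac{\theta_k}{k+1}.
\]
Given the vector of a vertex, the other vectors fall into its cap independently with probability $p$. So the edges at any single vertex are distributed exactly as in $\ER(n,p)$. The first claim is the reduction used in \cite{LMSY22}.

\begin{claim}\label{claim:chain}
$\dkl(\Geo_d(n,p)\|\ER(n,p))\le nI_0$.
\end{claim}

\begin{proof}
By the chain rule and the preceding observation, the left side equals
\[
\sum_{m=2}^nI\big(N_{\bG}(m)\cap[m-1]\,;\,\bG_{m-1}\big).
\]
By symmetry, the $m$th term equals $I(N_{\bG}(n)\cap[m-1];\bG_{m-1})$. This is at most $I_0$ by data processing.
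\end{proof}

\subsection{Two bounds on the posterior}

\begin{claim}\label{claim:one}
For $0\le k\le n-1$, we have $\theta_k\le4I_k+16kp$.
\end{claim}

\begin{proof}
Let $\bh$ be the conditional density of $\bv_n$ given $(\calF_k,\bN_k)$. Since $\bv_n$ is independent of $\calF_k$, Pinsker's inequality and the chain rule give
\[
\E\|\bh-1\|_1^2\le2I\big(\bv_n;(\calF_k,\bN_k)\big)=2I(\bv_n;\bN_k\mid\calF_k)\le2I_k .
\]
We obtain $\bphi_k$ from $\bh$ by also revealing $N_{\bG}(n)\cap[k]$. Let $\bm\beta$ be the probability, given $(\calF_k,\bN_k)$, that this set is nonempty, so that $\E\bm\beta\le kp$. If the set is empty, then $\bphi_k$ is $\bh$ conditioned on an event of probability $1-\bm\beta$, and $\|\bphi_k-\bh\|_1=2\bm\beta$. Otherwise $\|\bphi_k-\bh\|_1\le2$. Hence
\[
\E\|\bphi_k-\bh\|_1^2\le4\E\bm\beta^2+4kp\le8kp .
\]
Now apply the triangle inequality and $(a+b)^2\le2a^2+2b^2$.
\end{proof}

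\begin{claim}\label{claim:many}
If $T\subseteq\{k+1,\ldots,n-1\}$ has size $t\ge1$, then $\E\|\bff_{k,T}-1\|_1^2\le t^3(k+1)\theta$.
\end{claim}

\begin{proof}
By symmetry, take $T=\{k+1,\ldots,k+t\}$. For $0\le j<t$, let $\bh_j$ be the conditional density of $\bv_{k+j+1}$ given $\calF_{k+j}$. It is a conditional expectation of the density of $\bv_{k+j+1}$ given $(\bG,\bv_1,\ldots,\bv_{k+j})$. By Jensen's inequality and symmetry,
\[
\E\|\bh_j-1\|_1^2\le\theta_{k+j}\le(k+t)\theta .
\]
Let $\bff^{(j)}$ be the conditional density of $(\bv_{k+1},\ldots,\bv_{k+j})$ given $\calF_k$, viewed as a function of $t$ vectors. Thus $\bff^{(0)}=1$ and $\bff^{(t)}=\bff_{k,T}$. Factoring $\bff^{(j+1)}$ as a marginal density times a conditional density gives
\[
\|\bff^{(j+1)}-\bff^{(j)}\|_1=\E\big[\|\bh_j-1\|_1\mid\calF_k\big].
\]
By the triangle, Cauchy--Schwarz, and Jensen inequalities,
\[
\E\|\bff_{k,T}-1\|_1^2\le t\sum_{j=0}^{t-1}\E\|\bh_j-1\|_1^2\le t^2(k+t)\theta\le t^3(k+1)\theta.\qedhere
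\]
\end{proof}

\subsection{Bounding the relative entropy}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps$ be as in Lemma~\ref{lem:contract}. The law of $\bN_k$ is the measure $\mu$ of Lemma~\ref{lem:ie} with $U=\{k+1,\ldots,n-1\}$. Apply that lemma to the conditional law of $\bN_k$ given $(\calF_k,\bv_n)$, and take expectations. By \eqref{eq:contain},
\[
I_k\le2e^{3\alpha}\sum_{\emptyset\ne T\subseteq U}(2p)^{|T|}\,\E\psi(\br_{k,T}(\bv_n)-1).
\]
There are at most $n^t/t!$ sets of size $t$. So \eqref{eq:contract} and Claim~\ref{claim:many} give
\begin{equation}\label{eq:Ik}
I_k\le2e^{3\alpha}\sum_{t\ge1}\frac{(2\alpha C)^t}{t!}\left(\eps t^3(k+1)\theta+n^{-2}\right)\le C_1\left(\eps(k+1)\theta+n^{-2}\right),
\end{equation}
where $C_1$ depends only on $\alpha$. Substitute this into Claim~\ref{claim:one}, divide by $k+1$, and maximize over $k$:
\[
\theta\le4C_1\eps\,\theta+4C_1n^{-2}+16p .
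\]
If the constant in the hypothesis on $d$ is large enough, then $4C_1\eps\le\frac12$. As $\theta\le4$ is finite, it follows that $\theta\le Cp$. Finally, by Claim~\ref{claim:chain}, the case $k=0$ of \eqref{eq:Ik}, and $\eps\ge\frac1n$,
\[
\dkl(\Geo_d(n,p)\|\ER(n,p))\le C_1\left(\eps n\theta+\tfrac1n\right)\le C\eps.\qedhere
\]
\end{proof}

\begin{thebibliography}{DMSWX26b}

\bibitem[Bal97]{Bal97} K.~Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}, MSRI Publications 31, 1997.

\bibitem[BBN20]{BBN20} M.~Brennan, G.~Bresler, and D.~Nagaraj. Phase transitions for detecting latent geometry in random graphs. \emph{Probability Theory and Related Fields}, 178, 2020.

\bibitem[BDER16]{BDER16} S.~Bubeck, J.~Ding, R.~Eldan, and M.~Z. R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures \& Algorithms}, 49(3):503--532, 2016.

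\bibitem[Bir42]{Bir42} Z.~W. Birnbaum. An inequality for Mill's ratio. \emph{Annals of Mathematical Statistics}, 13, 1942.

\bibitem[CKPZ18]{CKPZ18} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, and L.~Zdeborov\'a. Information-theoretic thresholds from the cavity method. \emph{Advances in Mathematics}, 333, 2018.

\bibitem[CT06]{CT06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem[DGLU11]{DGLU11} L.~Devroye, A.~Gy\"orgy, G.~Lugosi, and F.~Udina. High-dimensional random geometric graphs and their clique number. \emph{Electronic Journal of Probability}, 16, 2011.

\bibitem[DMSWX26a]{DMSWX26a} H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu. Resolution of the detection threshold conjecture for random geometric graphs in the $d>n$ regime. arXiv:2607.02013, 2026.

\bibitem[DMSWX26b]{DMSWX26b} H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu. Sharp detection thresholds for random geometric graphs with polynomial average degrees. arXiv:2610.08517, 2026.

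\bibitem[HMS26]{HMS26} Z.~Hunter, A.~Milojevi\'c, and B.~Sudakov. Distinguishability threshold for random geometric graphs. arXiv:2607.22480, 2026.

\bibitem[Led01]{Led01} M.~Ledoux. \emph{The Concentration of Measure Phenomenon}. American Mathematical Society, 2001.

\bibitem[LMSY22]{LMSY22} S.~Liu, S.~Mohanty, T.~Schramm, and E.~Yang. Testing thresholds for high-dimensional sparse random geometric graphs. In \emph{STOC}, 2022. arXiv:2111.11316.

\bibitem[Mon08]{Mon08} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Transactions on Telecommunications}, 19, 2008.

\bibitem[MWX26]{MWX26} C.~Mao, Y.~Wu, and J.~Xu. Random geometric graphs with smooth kernels: sharp detection threshold and a spectral conjecture. arXiv:2602.14998, 2026.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

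\bibitem[Ver18]{Ver18} R.~Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\end{thebibliography}

\appendix
\section{Extending the analysis to the conjectured threshold}\label{app:sharp}

Here we prove Theorem~\ref{thm:sharp} by choosing a better set $B$ in \eqref{eq:split}. We need one more standard fact, concentration of measure on a product of spheres; see \cite[Chapters 2 and 5]{Led01}.

\begin{fact}\label{fact:levy}
Let $d\ge3$, and let $\phi:(\Sph)^t\to\R$ be $1$-Lipschitz for the Euclidean distance on $\R^{dt}$. Then $\|\phi-\int\phi\,d\rho\|_q\le C\sqrt{q/d}$ for all $q\ge1$, where $C$ is an absolute constant.
\end{fact}

Keep the notation of Section~\ref{sec:nbhd}, with $t\le\ell$. Given $\calF_k$, draw $\by$ and $\by'$ independently from the density $\bh=\frac12(\bff+1)$. Since $\E\bff=1$ pointwise, each of $\by$ and $\by'$ is unconditionally uniform. On $\calE$ we have $\bh\le e^M$. The point of the next lemma is that the dependence between the two samples costs $M/d$ rather than $\sqrt{M/d}$.

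\begin{lemma}\label{lem:overlap}
For every $q\ge\ell$,
\[
\big(\E[\Delta(\by,\by')^q\,\Ind_{\calE}]\big)^{1/q}\le C\left(\sqrt{\frac qd}+\frac{M+q}{d}\right).
\]
\end{lemma}

\begin{proof}
For $w\in\R^t$ write $yw=\sum_iw_iy_i$. If $|w|\le1$, the map $y\mapsto yw$ is $1$-Lipschitz. The unit sphere of $\R^{2t}$ has a $\frac14$-net of size at most $9^{2t}$, and the operator norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on the net \cite[Sections 4.2 and 4.4]{Ver18}. Since $q\ge t$, taking a maximum over the net costs a factor of at most $81$ in $L^q$. So it suffices to fix a unit vector $(w,w')$ and bound, on $\calE$, the three terms of
\[
\big(|\by w|^2-|w|^2\big)+\big(|\by'w'|^2-|w'|^2\big)+2\langle\by w,\by'w'\rangle .
\]

For the first term, $\by$ is uniform and $\phi(y)=|yw|$ satisfies $\int\phi^2\,d\rho=|w|^2$. Fact~\ref{fact:levy} with exponent $2$ shows that $\int\phi\,d\rho$ is within $C/\sqrt d$ of $|w|$. With exponent $2q$ it then gives $\|\phi-|w|\|_{2q}\le C\sqrt{q/d}$. By Cauchy--Schwarz, $\|\phi^2-|w|^2\|_q\le C(\sqrt{q/d}+q/d)$. The second term is handled in the same way.

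For the third term, condition on an outcome of $\calF_k$ in $\calE$, so that $\bh$ is a fixed density $h\le e^M$. Put $\lambda=\sqrt{(M+q)/d}$. For any function $\phi$ we have $\|\phi\|_{L^q(h)}\le\|\phi\|_{L^{q+M}(h)}\le e\|\phi\|_{q+M}$. So by Fact~\ref{fact:levy}, every $1$-Lipschitz $\phi$ satisfies
\begin{equation}\label{eq:tilt}
\Big\|\phi-\int\phi\,d\rho\Big\|_{L^q(h)}\le C\lambda .
\end{equation}
Define a seminorm on $\R^d$ by $\|x\|_*=(\int|\langle x,y'w'\rangle|^q\,h(y')\,d\rho(y'))^{1/q}$. Applying \eqref{eq:tilt} to $y'\mapsto\langle x,y'w'\rangle$ gives $\|x\|_*\le C\lambda|x|$. Hence the function $F(y)=\|yw\|_*$ is $C\lambda$-Lipschitz.

To bound its mean, apply Fact~\ref{fact:levy} to $y\mapsto\langle yw,y'w'\rangle$ for each fixed $y'$, and then \eqref{eq:tilt} to $y'\mapsto|y'w'|$:
\[
\int F\,d\rho\le\|F\|_q\le C\sqrt{q/d}\,\Big(\int|y'w'|^q\,h(y')\,d\rho(y')\Big)^{1/q}\le C\sqrt{q/d}\,(1+\lambda).
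\]
One more use of \eqref{eq:tilt} gives $\|F\|_{L^q(h)}\le C(\sqrt{q/d}+\lambda^2)$. The left side is exactly the conditional $L^q$ norm of $\langle\by w,\by'w'\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Section~\ref{sec:tv} uses only that \eqref{eq:contract} holds for some $\eps$ between $\frac1n$ and a small constant. So it suffices to prove \eqref{eq:contract} with $\eps=\gamma$, and we may assume that $\gamma$ is smaller than any given constant. The proof of Lemma~\ref{lem:contract} up to and including \eqref{eq:split} needs only $d\ge\ell^3$. It remains to bound the two terms of \eqref{eq:split} when $t\le\ell$.

Let $\bm u=u(\by,\by')$, and let $j\ge1$ be an integer. Apply Lemma~\ref{lem:overlap} with $q=j\ell$. Since $M=O(\ell^2)$ and $d\ge\ell^3$, the $L^q$ norm of $\bm u\Ind_{\calE}$ is at most
\[
C\left(\sqrt{j\ell^3/d}+j\ell^3/d\right)+\gamma\le Cj\gamma .
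\]
By Markov's inequality there is a constant $A$ such that, for all $j\ge1$,
\[
\Pr[\calE\text{ and }\bm u>jA\gamma]\le e^{-j\ell}=n^{-j}.
\]

Take $B=\{u>4A\gamma\}$. Outside $B$, Lemma~\ref{lem:caps} gives $|Z-1|\le C^t\gamma$. Where $jA\gamma<u\le(j+1)A\gamma$, it gives
\[
|Z-1|\le C\ell^2e^{CA\gamma j\ell}\le C\ell^2n^{j/4},
\]
because $\gamma$ is small. The expectation over $\calE$ of the integral in \eqref{eq:split} is therefore
\[
4\,\E\big[|Z(\by,\by')-1|\,\Ind_{\calE}\,\Ind[\bm u>4A\gamma]\big]\le C\ell^2\sum_{j\ge4}n^{-3j/4}\le n^{-2}.
\]
This proves \eqref{eq:contract} with $\eps=\gamma$, and the theorem follows.
\end{proof}

\end{document}
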